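\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amscd,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newcommand\Cx{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bA{\mathbb{A}}
\newcommand\bP{\mathbb{P}}
\newcommand\sO{\mathscr{O}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sF{\mathscr{F}}
\newcommand\sG{\mathscr{G}}
\newcommand\sM{\mathscr{M}}
\newcommand\sN{\mathscr{N}}
\newcommand\sT{\mathscr{T}}
\newcommand\cJ{\mathcal{J}}
\newcommand\m{\mathfrak{m}}
\newcommand\rH{\mathrm{H}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\co{\colon\thinspace}
\newcommand\half{\tfrac{1}{2}}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\lct{lct}
\DeclareMathOperator\codim{codim}
\DeclareMathOperator\jdim{jdim}
\DeclareMathOperator\sdim{sdim}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Ext{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
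\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We establish analogues of Krull's height theorem and of Skoda's theorem for $(-2)$-shifted symplectic derived stacks, and hence for moduli of sheaves on Calabi--Yau fourfolds. On every irreducible component, the Krull dimension and the normalised dimension of the jet schemes add up to at least the virtual dimension. Skoda's containment holds with half the number of equations: if $f_1^2+\ldots+f_r^2=0$ on a smooth complex variety and $I=(f_1,\ldots,f_r)$, then $\cJ(I^{r/2})\subset I$. Both results are sharp, and neither requires any homogeneity. We deduce criteria for a point to survive in every deformation, with no assumption of properness or orientability.
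\end{abstract}

\title{Krull and Skoda theorems for $(-2)$-shifted symplectic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Moduli of sheaves on Calabi--Yau fourfolds carry $(-2)$-shifted symplectic structures in the sense of \cite{PTVV}. By the Darboux theorems of \cite{BBJ,BG}, the underived truncation $\pi^0X$ of a $(-2)$-shifted symplectic derived scheme $X$ is \'etale locally cut out of a smooth variety $U$ by functions satisfying
\[
f_1^2+\ldots+f_r^2=0,
\]
and the virtual dimension is $\dim X=2\dim U-r$. Virtual fundamental classes for such objects were constructed by means of real derived manifolds in \cite{BJ}, by deformation quantisation in \cite{Pri}, and by square root Euler classes in \cite{OT}. They all have complex dimension $\half\dim X=\dim U-\frac r2$, as if there were only $\frac r2$ equations.

For a quasi-smooth derived scheme of virtual dimension $d$, the number $d$ controls far more than the degree of a homology class. Krull's theorem says that every component has dimension at least $d$. Skoda's theorem \cite{Sko,BS} constrains the scheme structure, by placing the multiplier ideal $\cJ(I^{\dim U-d})$ inside the ideal $I$ of equations. We ask how much of this survives for $(-2)$-shifted symplectic structures, with $\half\dim X$ in place of $d$. The constructions above do not give an answer, since the half of the equations kept in \cite{BJ} is not holomorphic, and since virtual classes often vanish. In fact the obvious analogue of Krull's theorem is false: $\pi^0X$ can be a single point while $\dim X$ is arbitrarily large (Example \ref{conicex}).

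Our main results are Theorems \ref{krullthm} and \ref{skodathm}, and their global form Theorem \ref{globalthm}. For $I=(f_1,\ldots,f_r)$ as above, Theorem \ref{krullthm} shows that
\[
\codim Y+\lct_Y(I)\le r
\]
for every irreducible component $Y$ of the zero locus, where $\lct_Y$ is the log canonical threshold at the generic point of $Y$. By \cite{Mus1}, this can be written intrinsically as
\[
\dim Y+\jdim_Y\pi^0X\ \ge\ \dim X,
\]
where the jet dimension $\jdim$ is the growth rate of the dimensions of the jet schemes. Thus the jet dimension is never less than $\half\dim X$, and any shortfall in the Krull dimension forces at least as large an excess of jets. Theorem \ref{skodathm} shows that Skoda's theorem survives without modification:
\[
\cJ(I^{r/2})\subset I,\qquad\text{and in particular}\qquad \overline{I^{\lceil r/2\rceil}}\subset I .
\]
Both bounds are attained simultaneously, for every $\dim X\ge0$ and every Krull dimension between $0$ and $\half\dim X$.

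In \cite[\S 3.3]{Pri}, the functions $f_i$ are regarded as a map to the quadric cone $Q_r$, and the virtual class is pulled back from the topology of that cone. Our arguments use the same map, but draw on coherent cohomology and Hodge filtrations. In \S\ref{krullsn} we cut $U$ down to a complete intersection which is finite over a smaller quadric cone, and apply the trace on differential forms to the classes which violate Bott vanishing there. In \S\ref{skodasn} we divide the $f_i$ into two halves, so that a single function $F$ is a sum of squares in two ways. The hypersurface $F=0$ is then singular along two complete intersections, and strictness of the Hodge filtration on $\sO_U[F^{-1}]$ produces functions with prescribed values on both.

In \S\ref{globalsn} we pass to stacks, and extend the first inequality to Lagrangians in $(-1)$-shifted symplectic derived schemes. Proposition \ref{persistprop} then shows that if either of our two lower bounds involving the jet dimension is exceeded by less than $1$ at some point, that point survives in every deformation.

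The closest precedents for Theorem \ref{krullthm} concern the case $\codim Y=r-1$, which amounts to a finite cover of $Q_r$ by a smooth germ. For homogeneous maps these are excluded for $r\ge4$ by Lazarsfeld's theorem \cite{Laz1} (see also \cite{PS}), and finite images of smooth germs have recently been shown to be quotient singularities \cite{FC}. The idea of obstructing finite covers by combining traces with the failure of Bott vanishing is not new; see \cite{KT}. Isolated zeros in the case $r=2\dim U$ are studied in \cite{KORT}. Theorem \ref{skodathm} relies on Saito's theory \cite{Sai1,Sai2,Sai3}, and on the Hodge ideals of a node from \cite{MP}.

We do not determine the best bound for $\codim Y$ in terms of $r$ alone; Remark \ref{openrmk} records what we know.

\subsection*{Notation}

All schemes and stacks are locally of finite presentation over $\Cx$, apart from spectra of henselian local rings and their open subschemes. Varieties are irreducible. As in \cite{Pri}, we write $\pi^0X$ for the underived truncation of $X$, and $\dim X$ for the rank of its cotangent complex. We write $Q_r\subset\bA^r$ for the zero locus of a non-degenerate quadratic form, with $Q_r^*:=Q_r\setminus\{0\}$ and $\bP Q_r$ the projective quadric. The integral closure of an ideal $I$ is $\overline I$.

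\tableofcontents

\section{Dimensions and isotropic sections}\label{setupsn}

\subsection{Jet dimension and Skoda dimension}

\subsubsection{Multiplier ideals}

Take a non-zero ideal sheaf $I$ on a smooth variety $U$. Choose a log resolution $\varpi\co\tilde U\to U$ which is an isomorphism away from the zero locus of $I$, with $I\sO_{\tilde U}=\sO_{\tilde U}(-G)$. For real $c\ge0$, the multiplier ideal is
\[
\cJ(I^c):=\varpi_*\sO_{\tilde U}(K_{\tilde U/U}-\lfloor cG\rfloor).
\]
Equivalently, $g$ lies in the stalk $\cJ(I^c)_z$ if and only if $A(v)+v(g)>c\,v(I)$ for every divisorial valuation $v$ whose centre contains $z$, where $A(v)>0$ is the log discrepancy. The threshold $\lct_z(I)$ is the least $c$ with $\cJ(I^c)_z\ne\sO_{U,z}$. It is at most the codimension of any component of the zero locus through $z$. By convention, $\cJ(0^c)=0$ for $c\ge0$, and $\cJ(I^c)=\sO_U$ for all $I$ when $c<0$.

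We will use the following standard properties for non-zero ideals, from \cite[Chapter 9]{Laz2} and, for (M4), from \cite{Mus2}.
\begin{enumerate}
\item[(M1)] The ideal $\cJ(I^c)$ depends only on $\overline I$, and equals $\cJ(I^{c+\epsilon})$ for small $\epsilon>0$. For $c\ge0$ we have $\overline{I^m}\cdot\cJ(I^c)\subset\cJ(I^{c+m})$.
\item[(M2)] (Skoda's theorem) If $I$ is generated by $m$ elements, then $\cJ(I^m)\subset I$.
\item[(M3)] Multiplier ideals commute with smooth pullback, and with restriction to a general fibre of a smooth morphism.
\item[(M4)] For ideals $I$ on $U$ and $I'$ on $U'$, and $c\ge0$, on $U\by U'$ we have
\[
\cJ((I+I')^c)=\sum_{a+b=c,\ a,b\ge0}\cJ(I^a)\cdot\cJ(I'^b).
\]
In particular, log canonical thresholds are additive in products.
\item[(M5)] (Inversion of adjunction) If $t=0$ defines a smooth divisor $H$ through $z$, and $0\le c<\lct_z(I\sO_H)$, then $A(v)\ge v(t)+c\,v(I)$ for all $v$ whose centre contains $z$. In particular, $\lct_z(I)\ge\lct_z(I\sO_H)$.
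\end{enumerate}

\subsubsection{The intrinsic filtration}

\begin{definition}
Given a closed subscheme $Z$ of a smooth variety $U$, with ideal $I$, define an increasing filtration of $\sO_Z$ by ideals
\[
\cJ_{\lambda}(Z):=\cJ(I^{\dim U-\lambda})\cdot\sO_Z,\qquad\lambda\in\mathbb{R}.
\]
\end{definition}

\begin{lemma}\label{intrinsiclemma}
The ideals $\cJ_\lambda(Z)$ do not depend on the embedding. Under a smooth morphism $Z'\to Z$ of relative dimension $e$, the ideal $\cJ_\lambda(Z)$ pulls back to $\cJ_{\lambda+e}(Z')$.
\end{lemma}
\begin{proof}
First compare $Z\subset U$ with $Z\by\{0\}\subset U\by\bA^1$, writing $y$ for the new co-ordinate. We need to see that $\cJ((I+(y))^{c+1})$ reduces to $\cJ(I^c)$ modulo $y$. For $I=0$ or $c<0$, this follows from the conventions. Otherwise, (M4) expresses the ideal as $\sum_{a+b=c+1}\cJ(I^a)y^{\lfloor b\rfloor}$. Modulo $y$, only the terms with $a>c$ remain, and their sum is $\cJ(I^c)$ by (M1).

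Given embeddings in $U$ and $U'$, we compare each with the diagonal embedding in $U\by U'$. As $U'$ is smooth, the map $Z\to U'$ extends to $U$ \'etale locally. The graph of an extension is a section of $U\by U'\to U$, so the pair $(U\by U',Z)$ is \'etale locally isomorphic to $(U\by\bA^{\dim U'},Z\by\{0\})$. Independence now follows from (M3) and the first paragraph. The last statement also follows from (M3), since $Z'$ is locally the pullback to $Z$ of a smooth $U$-scheme.
\end{proof}

The filtration is therefore defined for all schemes and Deligne--Mumford stacks.

\begin{definition}
For a point $z\in Z$, not necessarily closed, define the jet dimension and the Skoda dimension by
\[
\jdim_zZ:=\sup\{\lambda: \cJ_\lambda(Z)_z\ne\sO_{Z,z}\},\qquad
\sdim_zZ:=\sup\{\lambda: \cJ_\lambda(Z)_z=0\}.
\]
When $z$ is the generic point of a component $Y$, we write $\jdim_Y$ and $\lct_Y$.
\end{definition}

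Thus $\jdim_zZ=\dim U-\lct_z(I)$, and this number is at least $\sdim_zZ$ and at least the dimension of every component through $z$. The name comes from Musta\c t\u a's theorem \cite{Mus1}, which says that for $Z$ of finite type with jet schemes $J_mZ$,
\[
\max_{z\in Z}\jdim_zZ=\sup_{m\ge0}\frac{\dim J_mZ}{m+1}.
\]
If $Z$ is the truncation of a quasi-smooth derived scheme of virtual dimension $d$, then (M2) says that $\sdim_zZ\ge d$.

\begin{example}
The Skoda dimension sees nilpotents which the other two dimensions miss. For the line with an embedded point given by $I=(x^2,xy)\subset\Cx[x,y]$, we have $\lct_0(I)=1$, with $\cJ(I^c)=(x)$ for $1\le c<\frac32$ and $\cJ(I^{3/2})=I$. At the origin, the Krull and jet dimensions are therefore $1$, while the Skoda dimension is $\half$.
\end{example}

\subsection{Isotropic sections}\label{isotropicsn}

\begin{definition}
An isotropic section of rank $r$ on a smooth variety $U$ consists of a rank $r$ vector bundle $\sE$ with a non-degenerate symmetric form $Q$, together with a section $\phi$ satisfying $Q(\phi,\phi)=0$. We write $Z\subset U$ for the zero scheme of $\phi$, and $I$ for its ideal.
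\end{definition}

By \cite[Theorem 5.18]{BBJ}, the truncation of a $(-2)$-shifted symplectic derived scheme $X$ is locally of this form, with
\begin{equation}\label{dimeqn}
\dim X=2\dim U-r.
\end{equation}
Conversely, the Darboux forms of \cite[\S 5]{BBJ} associate such an $X$ to every isotropic section, locally on $U$. For the description of $(\sE,Q,\phi)$ in terms of the Poisson bracket, see \cite[\S 3.2]{Pri}.

\'Etale locally, $\sE$ has an orthonormal frame, making $\phi$ a morphism $U\to Q_r$. If $\phi\ne0$, we then have morphisms
\[
U\setminus Z\to Q_r^*,\qquad \tilde\phi\co\tilde U\to\bP Q_r,
\]
the latter defined by regarding the components of $\phi$ as generating sections of $\sO_{\tilde U}(-G)$.

For $r\ge3$, the group $\mathrm{SO}_r$ acts transitively on both targets, so Kleiman's theorem \cite{Kle} applies. It says that for a morphism from a smooth variety to either target, the preimage of a general translate of a smooth locally closed subscheme of codimension $e$ is empty or smooth of pure codimension $e$. We will say that a frame is \emph{general} if it has been moved by a general element of $\mathrm{SO}_r(\Cx)$.

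\begin{example}\label{conicex}
The parametrisation of a plane conic gives an isotropic section $(s^2,st,t^2)$ of rank $3$ on $\bA^2$, for the form $z_1z_3-z_2^2$. Its ideal is $\m^2$ for $\m=(s,t)$, and $\cJ((\m^2)^c)=\m^{\lfloor2c\rfloor-1}$, where non-positive powers denote the unit ideal. For the associated derived scheme $C$, we thus have
\[
\dim C=1,\qquad\dim\pi^0C=0,\qquad\jdim\pi^0C=1,\qquad\sdim\pi^0C=\half.
\]
By (M4), all four numbers are additive in products. For $X=T^*[-2]\bA^a\by C^b$, this gives
\[
\dim X=2a+b,\qquad\dim\pi^0X=a,\qquad\jdim\pi^0X=a+b,\qquad\sdim\pi^0X=a+\tfrac b2 .
\]
\end{example}

\section{The analogue of Krull's theorem}\label{krullsn}

\subsection{Complete intersections covering a quadric cone}

\subsubsection{Cohomology of polyvectors}

A surjection $\sF\to\sG$ of vector bundles with kernel $\sT$ gives rise to exact sequences
\begin{equation}\label{koszuleqn}
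0\to\Lambda^p\sT\to\Lambda^p\sF\to\Lambda^{p-1}\sF\ten\sG\to\ldots\to\sF\ten S^{p-1}\sG\to S^p\sG\to0,
\end{equation}
functorial in the surjection. We write $\partial\co\rH^0(S^p\sG)\to\rH^p(\Lambda^p\sT)$ for the iterated connecting map.

\begin{lemma}\label{connectinglemma}
Let $V$ be the punctured spectrum of a Cohen--Macaulay local ring of dimension $n$, and suppose that $\sF$ and $\sG$ are trivial bundles on $V$. Then for $1\le p\le n-2$, the map $\partial$ identifies $\rH^p(V,\Lambda^p\sT)$ with the cokernel of $\rH^0(V,\sF\ten S^{p-1}\sG)\to\rH^0(V,S^p\sG)$.
\end{lemma}
\begin{proof}
We have $\rH^i(V,\sO_V)=0$ for $0<i<n-1$. The terms of the resolution \eqref{koszuleqn} thus have no cohomology in degrees $1,\ldots,p$, so their global sections calculate $\rH^p(V,\Lambda^p\sT)$.
\end{proof}

\subsubsection{Traces}

A finite surjective morphism $h\co V'\to V$ of smooth complex varieties has trace maps $\Tr\co h_*\Omega^j_{V'}\to\Omega^j_V$, satisfying
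\begin{equation}\label{traceeqn}
\Tr(h^*\alpha\wedge\beta)=\alpha\wedge\Tr(\beta),\qquad\Tr(h^*\alpha)=(\deg h)\,\alpha;
\end{equation}
see \cite{Gar}. At the generic point they are given by the trace of the field extension. Their regularity can be checked in codimension $1$, where $h$ is \'etale locally given by raising one co-ordinate to a power. The same construction applies to the regular punctured spectra of the henselian rings below.

\begin{proposition}\label{traceprop}
Let $(R,\m)$ be the henselisation of a smooth variety of dimension $n+k$ at a closed point, with $n\ge2$ and $k\ge0$. Take $u_1,\ldots,u_k,h_0,\ldots,h_n\in\m$ and $w_1,\ldots,w_k\in R$ with
\[
\sum_{j=0}^nh_j^2+\sum_{i=1}^ku_iw_i=0.
\]
Assume that the ideal $J:=(u_1,\ldots,u_k,h_1,\ldots,h_n)$ is $\m$-primary, and that $R/(u_1,\ldots,u_k)$ is regular away from its closed point. Then
\[
h_0\cdot(w_1,\ldots,w_k)^{n-2}\not\subset J.
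\]
\end{proposition}
\begin{proof}
Set $B:=R/(u_1,\ldots,u_k)$, and let $(A,\m_A)$ be the henselisation of $\Cx[z_0,\ldots,z_n]/(q)$ at the origin, for $q=\sum z_j^2$. Both rings are complete intersections of dimension $n\ge2$ with isolated singularities, and hence are normal domains. The map $A\to B$ sending $z_j$ to $h_j$ is quasi-finite, so it is finite because the rings are henselian. It induces a finite surjection $h\co V'\to V$ between the punctured spectra of $B$ and $A$.

By adjunction, there are nowhere vanishing $n$-forms $\nu$ on $V$ and $\nu'$ on $V'$. Define $\tau\co h_*\sO_{V'}\to\sO_V$ by
\[
\Tr(b\nu')=\tau(b)\nu.
\]
On global sections this gives an $A$-linear map $\tau\co B\to A$. Write $p:=n-2$ and $W:=(w_1,\ldots,w_k)B$. We claim that
\begin{equation}\label{claimeqn}
\tau(W^p)=A.
\end{equation}
For $p=0$, this is the surjectivity of $\Tr$ given by \eqref{traceeqn}, so assume that $p\ge1$.

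The tangent bundles $\sT'$ of $V'$ and $\sT$ of $V$ are the kernels of surjections given by $du=(du_i)_i$ and $dq$. Differentiating the quadratic relation and reducing modulo the $u_i$ gives a commutative diagram
\[
\begin{CD}
0@>>>\sT'@>>>\sO_{V'}^{n+k}@>{du}>>\sO_{V'}^k@>>>0\\
@.@V{dh}VV@V{dh}VV@VV{-w}V@.\\
0@>>>h^*\sT@>>>\sO_{V'}^{n+1}@>{h^*dq}>>\sO_{V'}@>>>0.
\end{CD}
\]
We now apply \eqref{koszuleqn} to both rows, and use the projection formula $h_*h^*\Lambda^p\sT=\Lambda^p\sT\ten h_*\sO_{V'}$. The result is a commutative diagram
\[
\begin{CD}
S^p(B^k)@>{S^p(-w)}>>B@>{\tau}>>A\\
@V{\partial}VV@V{\partial}VV@VV{\partial}V\\
\rH^p(V',\Lambda^p\sT')@>{\Lambda^pdh}>>\rH^p(V',h^*\Lambda^p\sT)@>{1\ten\tau}>>\rH^p(V,\Lambda^p\sT).
\end{CD}
\]
By Lemma \ref{connectinglemma}, the left-hand vertical map is surjective. The partial derivatives of $q$ generate $\m_A$, so the same lemma identifies the right-hand vertical map with the quotient $A\to A/\m_A$.

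Next, identify $\Lambda^p\sT'$ with $\Omega^{n-p}_{V'}$ and $\Lambda^p\sT$ with $\Omega_V^{n-p}$, by means of the contractions characterised by $\alpha\wedge(\xi\lrcorner\nu)=\langle\alpha,\xi\rangle\nu$ and likewise for $\nu'$. For local sections $\alpha$ of $\Omega^p_V$ and $\xi$ of $h_*\Lambda^p\sT'$, we have
\[
\alpha\wedge\Tr(\xi\lrcorner\nu')=\Tr(\langle h^*\alpha,\xi\rangle\nu')=\tau(\langle\alpha,\Lambda^pdh(\xi)\rangle)\,\nu .
\]
Thus the composite along the bottom row is the map induced by $\Tr\co h_*\Omega^{n-p}_{V'}\to\Omega_V^{n-p}$. By \eqref{traceeqn}, this map of sheaves is a split surjection, so it is surjective on $\rH^p$. The composite $S^p(B^k)\to A/\m_A$ is therefore surjective, which proves \eqref{claimeqn}.

Finally, if $h_0W^p$ were contained in $(h_1,\ldots,h_n)B$, then applying $\tau$ would give $z_0\in(z_1,\ldots,z_n)A$. This is false, because $A/(z_1,\ldots,z_n)=\Cx[z_0]/(z_0^2)$.
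\end{proof}

\subsection{Codimension and log canonical thresholds}

\begin{theorem}\label{krullthm}
Given an isotropic section of rank $r$ on a smooth complex variety $U$, with ideal $I$, every irreducible component $Y$ of the zero scheme satisfies
\[
\codim_UY+\lct_Y(I)\le r.
\]
\end{theorem}
\begin{proof}
Write $N:=\codim_UY$. Since $\lct_Y(I)\le N$, we may assume that $2N>r$. By (M3), we may also assume that $\sE$ has an orthonormal frame. The square of any one component of $\phi$ then lies in the ideal generated by the others, so $N\le r-1$ by Krull's theorem. In particular, $r\ge3$.

We must show that $\cJ(I^{r-N})$ is not the unit ideal at the generic point of $Y$. Suppose that it is. After shrinking $U$, we may assume that $\cJ(I^{r-N})=\sO_U$, that $Z$ has support $Y$, and that there is a smooth morphism $U\to\bA^{\dim Y}$ which is \'etale on $Y$. By (M3), we can replace $U$ with a neighbourhood of a point of $Y$ in a general fibre. We are thus reduced to the case where $\dim U=N$ and $Z$ is supported at a single point $z$.

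Set
\[
k:=r-N-1\ge0,\qquad n:=N-k=2N-r+1\ge2,
\]
so that $r=2k+n+1$. Choose linear co-ordinates on $\bA^r$ in which the quadratic form is $\sum_{j=0}^nh_j^2+\sum_{i=1}^ku_iw_i$. Take a general frame for $\sE$, and use the same letters for the components of $\phi$.

The linear space $K:=\{u=0,\,h=0\}$ lies in $Q_r$. Its projectivisation is either empty or of codimension $r-k-1=N$ in $\bP Q_r$. The components of $G$ have dimension $N-1$, so $\tilde\phi^{-1}(\bP K)$ is disjoint from $G$ by Kleiman's theorem. After shrinking $U$ around $z$, this preimage is empty. Now, the equations $u_1=\ldots=u_k=h_1=\ldots=h_n=0$ define $K$ as a subset of $Q_r$. The ideal
\[
J:=(u_1,\ldots,u_k,h_1,\ldots,h_n)\subset I
\]
therefore generates $\sO_{\tilde U}(-G)$, so $\overline J=\overline I$. As $J$ has $N$ generators, (M1) and (M2) give $\cJ(I^N)=\cJ(J^N)\subset J$. Since $(n-1)+(r-N)=N$, it follows that
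\begin{equation}\label{containeqn}
I^{n-1}=I^{n-1}\cdot\cJ(I^{r-N})\subset\cJ(I^N)\subset J.
\end{equation}

On the other hand, the subscheme $\{u=0\}$ of $Q_r\setminus K$ is smooth of codimension $k$, and $\phi$ maps $U\setminus\{z\}$ to $Q_r\setminus K$. By Kleiman's theorem again, the subscheme $\{u=0\}$ of $U$ is smooth away from $z$. Proposition \ref{traceprop} now shows that $h_0(w_1,\ldots,w_k)^{n-2}\not\subset J$, contradicting \eqref{containeqn}.
\end{proof}

\begin{remark}\label{openrmk}
When $k=0$, Proposition \ref{traceprop} forces $n=2$. The proof above thus also shows that $\codim Y\le r-2$ whenever $r\ge4$. In the other direction, the powers of $C$ in Example \ref{conicex} have $\codim Y=\frac{2r}{3}$. Theorem \ref{krullthm} gives $\codim Y\le\frac{2r}{3}$ whenever $\lct_Y(I)\ge\half\codim Y$, but we have not been able to prove this bound for arbitrary isotropic sections.
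\end{remark}

\section{The analogue of Skoda's theorem}\label{skodasn}

\subsection{Hodge filtrations}

We work with algebraic mixed Hodge modules \cite{Sai1}, denoting them by their underlying left $\sD$-modules, with increasing Hodge filtration $F_\bullet$. Beyond the standard functors, we need the following results.

\begin{enumerate}
\item[(H1)] Morphisms of mixed Hodge modules are strict for $F_\bullet$, and $F_\bullet$ commutes with smooth pullback \cite{Sai1}.
\item[(H2)] For a reduced divisor $D$ on a smooth variety $U$, the module $\sO_U(*D)$ underlies the direct image of the constant Hodge module on $U\setminus D$, and $F_p\sO_U(*D)\subset\sO_U((p+1)D)$ \cite{Sai3}.
\item[(H3)] The inclusion in (H2) is an equality at smooth points of $D$ for $p\ge0$, and at ordinary double points for $0\le p\le\half\dim U-1$ \cite[Theorem D]{MP}.
\item[(H4)] Let $\sN$ be the intersection Hodge module of a reduced equidimensional closed subscheme $Y\subset U$, and let $\varpi\co\tilde Y\to Y$ be a resolution. Then the lowest non-zero step of $F_\bullet\sN$ is $\varpi_*\omega_{\tilde Y}\ten\omega_U^{-1}$, compatibly with the standard identification on the smooth locus of $Y$ \cite{Sai2}.
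\end{enumerate}

\begin{lemma}\label{nodelemma}
Let $q=\sum_{i=1}^{2k}y_i^2$ on $\bA^{2k}$, with $k\ge2$, and let $\sD\delta$ be the simple $\sD$-module supported at the origin, where $y_i\delta=0$. Then there is a surjection
\[
\rho\co\sO[q^{-1}]\to\sD\delta
\]
of mixed Hodge modules with $\rho(q^{-k})=\delta$, where the target is a Tate twist of the constant Hodge module on the origin. The lowest non-zero step of its Hodge filtration is $F_{k-1}=\Cx\delta$.
\end{lemma}
\begin{proof}
Write $\sM:=\sO[q^{-1}]$, and $i$ for the inclusion of the origin. The largest quotient of $\sM$ supported at the origin is the mixed Hodge module $i_*\rH^0i^*\sM$. Because $q$ is homogeneous,
\[
\rH^0i^*\sM\cong\rH^{2k}(\{q\ne0\},\Q).
\]
The space $\{q\ne0\}$ fibres over $\Cx^*$ with fibre homotopy equivalent to $S^{2k-1}$, and the monodromy is the antipodal map, which has degree $1$. This group therefore has dimension $1$, giving a surjection $\rho$ of the required form.

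The Euler operator $\sum y_i\partial_i$ acts on $\partial^\alpha\delta$ with eigenvalue $-2k-|\alpha|$. Thus $\rho$ kills all homogeneous elements of degree greater than $-2k$, and sends $q^{-k}$ to a multiple of $\delta$. The identity
\[
\sum_i\partial_i^2(q^s)=4s(s+k-1)q^{s-1}
\]
shows that $q^{-k}$ generates $\sM$ as a $\sD$-module. The multiple is therefore non-zero, and we rescale $\delta$ to make it $1$. Finally, (H1)--(H3) give $F_{k-2}\sD\delta=\rho(\sO q^{1-k})=0$ and $F_{k-1}\sD\delta=\rho(\sO q^{-k})=\Cx\delta$.
\end{proof}

\subsection{Halving the exponent}

\subsubsection{Zero loci of large codimension}

\begin{proposition}\label{largeprop}
Take an isotropic section of rank $r=4k\ge8$, all of whose zero locus has codimension greater than $2k$. Then $\cJ(I^{2k})\subset I$.
\end{proposition}
\begin{proof}
The statement is \'etale local, so we may assume that $U$ is affine with a nowhere vanishing top form $\nu$, that $Z\ne\emptyset$, and that $\sE$ has a general orthonormal frame. Write the components of $\phi$ as $a_1,\ldots,a_{2k},b_1,\ldots,b_{2k}$, and set
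\[
F:=\sum_ia_i^2=-\sum_ib_i^2,\qquad Z_a:=\{a=0\},\qquad Z_b:=\{b=0\}.
\]
Thus $Z_a\cap Z_b=Z$. We use a superscript $\circ$ for the complement of $Z$ in $U$, $Z_a$ or $Z_b$.

The subscheme $\{a=0\}$ of $Q_r^*$ is smooth of codimension $2k$, so by Kleiman's theorem the same is true of $Z_a^\circ\subset U^\circ$. Every component of $Z_a$ has codimension at most $2k$, so none is contained in $Z$. It follows that $Z_a$ is a complete intersection in which $Z_a^\circ$ is dense, and hence that $Z_a$ is reduced. The same holds for $Z_b$. The morphism $a\co U\to\bA^{2k}$ is smooth near the non-empty set $Z_a^\circ$, so $F\ne0$.

Now take $g\in\Gamma(U,\cJ(I^{2k}))$. It suffices to find a function $\psi$ on $U$ with
\begin{equation}\label{interpeqn}
\psi|_{Z_a^\circ}=g|_{Z_a^\circ},\qquad\psi|_{Z_b^\circ}=0,
\end{equation}
because then $g-\psi\in(a_1,\ldots,a_{2k})$ and $\psi\in(b_1,\ldots,b_{2k})$, giving $g\in I$.

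We first interpret the condition on $g$. Let $\tilde Z_a\subset\tilde U$ be the preimage under $\tilde\phi$ of $\{a=0\}\subset\bP Q_r$, which is the zero scheme of $a$ as a section of $\sO_{\tilde U}(-G)^{2k}$. Apply Kleiman's theorem to $\tilde U$ and to each component of $G$. We find that $\tilde Z_a$ is smooth of codimension $2k$, with no component contained in $G$, so it is a resolution of $Z_a$. By adjunction,
\[
\omega_{\tilde Z_a}\cong\omega_{\tilde U}(-2kG)|_{\tilde Z_a}.
\]
The hypothesis on $g$ says precisely that $g\nu$ pulls back to a section of $\omega_{\tilde U}(-2kG)$. The residue $g\nu/(da_1\wedge\ldots\wedge da_{2k})$ on $Z_a^\circ$ therefore extends to a regular form on $\tilde Z_a$.

Next, consider the mixed Hodge module $\sM:=\sO_U[F^{-1}]$. Near $Z_a^\circ$, it is the smooth pullback of $\sO[q^{-1}]$ along $a$. Pulling back Lemma \ref{nodelemma} gives a surjection from $\sM$ to a Tate twist $\sN_a^\circ$ of the constant Hodge module on $Z_a^\circ$. The lowest step of the Hodge filtration is $F_{k-1}\sN_a^\circ=\sO_{Z_a^\circ}\delta_a$, where $\delta_a\ten\nu$ corresponds to $\nu/(da_1\wedge\ldots\wedge da_{2k})$ up to a non-zero constant. The surjection sends $\psi F^{-k}$ to $\psi\delta_a$. Since $Z_a^\circ$ is closed in $U^\circ$, the surjection extends by zero to the whole of $U^\circ$. The same construction applies to $b$, and $Z_a^\circ$ is disjoint from $Z_b^\circ$, so we have a surjection
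\[
\sM|_{U^\circ}\to\sN_a^\circ\oplus\sN_b^\circ,\qquad\psi F^{-k}\mapsto(\psi\delta_a,(-1)^k\psi\delta_b).
\]

Writing $j\co U^\circ\to U$ for the inclusion, adjunction turns this into a morphism
\[
\rho\co\sM\to\rH^0j_*(\sN_a^\circ\oplus\sN_b^\circ)
\]
of mixed Hodge modules on $U$, surjective over $U^\circ$. The intermediate extension $\sN_a\oplus\sN_b:=j_{!*}(\sN_a^\circ\oplus\sN_b^\circ)$ is the smallest subobject of the target which agrees with it over $U^\circ$. It is therefore contained in the image of $\rho$, and (H1) and (H2) give
\[
F_{k-1}\sN_a\oplus F_{k-1}\sN_b\ \subset\ \rho(F_{k-1}\sM)\ \subset\ \rho(\sO_U\cdot F^{-k}).
\]

Now $\sN_a$ is a Tate twist of the intersection Hodge module of $Z_a$. By (H4) and the regularity of the residue on $\tilde Z_a$, the section $g\delta_a$ lies in $\Gamma(U,F_{k-1}\sN_a)$. As $U$ is affine, there is a function $\psi$ with $\rho(\psi F^{-k})=(g\delta_a,0)$, and this is \eqref{interpeqn}.
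\end{proof}

\subsubsection{Reduction to large codimension}

The hypothesis of Proposition \ref{largeprop} says that the zero locus has less than its expected dimension, which is seldom the case. We can however always arrange it by multiplying by the derived scheme $C$ of Example \ref{conicex}. Nothing is lost in doing so, because $C$ attains the bound we are proving.

\begin{theorem}\label{skodathm}
Given an isotropic section of rank $r$ on a smooth complex variety, with ideal $I$, we have
\[
\cJ(I^{r/2})\subset I.
\]
In particular, $\overline{I^{\lceil r/2\rceil}}\subset I$ when $r\ge1$.
\end{theorem}
\begin{proof}
We may assume that $I\ne0$. Taking the orthogonal sum of $\phi$ with $(s^2,st,t^2)$ gives an isotropic section $\phi'$ of rank $r+3$ on $U\by\bA^2$, with ideal $I'=I+\m^2$. We show that the containment for $\phi'$ implies the containment for $\phi$.

Take $g\in\cJ(I^{r/2})$. For small $\epsilon>0$, we have $g\in\cJ(I^{r/2+\epsilon})$ by (M1), and $s\in\cJ((\m^2)^{3/2-\epsilon})$ by Example \ref{conicex}. Thus $gs\in\cJ(I'^{(r+3)/2})$ by (M4), so the containment for $\phi'$ gives $gs\in I'$. But
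\[
\sO_{U\by\bA^2}/I'\cong\sO_Z\ten_{\Cx}\Cx[s,t]/\m^2,
\]
and $s$ is non-zero in the second factor, so $g\in I$.

Repeating the construction $m$ times gives an isotropic section of rank $r+3m$, all of whose zero locus has codimension at least $2m$. Choose $m>r$ such that $r+3m$ is divisible by $4$ and at least $8$. Then $2m>\half(r+3m)$, so Proposition \ref{largeprop} applies. The final statement follows from (M1).
\end{proof}

\begin{remark}
The exponent $\frac r2$ cannot be lowered for any $r\ge2$. For a linear space of codimension $k$, cut out by the rank $2k$ section $(x_1,ix_1,\ldots,x_k,ix_k)$, we have $\cJ(I^c)=\sO_U$ for all $c<k$. Multiplying by $C$ gives examples of odd rank.
\end{remark}

\section{Global consequences}\label{globalsn}

\subsection{Derived Deligne--Mumford and Artin stacks}

\begin{theorem}\label{globalthm}
Let $X$ be a $(-2)$-shifted symplectic derived Deligne--Mumford stack over $\Cx$, of constant virtual dimension. Then
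\begin{enumerate}
\item every irreducible component $Y$ of $\pi^0X$ satisfies $\dim Y+\jdim_Y\pi^0X\ge\dim X$;
\item every point $z$ of $\pi^0X$ satisfies $\jdim_z\pi^0X\ge\sdim_z\pi^0X\ge\half\dim X$.
\end{enumerate}
For all integers $d\ge2a\ge0$, there is an example with $\dim X=d$ and $\pi^0X$ irreducible of dimension $a$, for which (1) and the bound on $\sdim$ in (2) are both equalities.
\end{theorem}
\begin{proof}
By Lemma \ref{intrinsiclemma}, the statements are \'etale local, so we may work in a Darboux chart as in \S\ref{isotropicsn}. Given \eqref{dimeqn}, they are then Theorems \ref{krullthm} and \ref{skodathm}. For the examples, take $b=d-2a$ in Example \ref{conicex}.
\end{proof}

\begin{remark}
Lemma \ref{intrinsiclemma} extends the jet and Skoda dimensions to Artin stacks: we calculate them on a smooth atlas and subtract its relative dimension. Let $X$ be a $(-2)$-shifted symplectic derived Artin $1$-stack, and take a point whose stabiliser has dimension $e$. By \cite[Theorem 2.10]{BBBBJ}, $\pi^0X$ has a smooth chart of relative dimension $e$ at that point which is the zero scheme of an isotropic section, with $\dim X=2\dim U-r-2e$. Thus (1) and (2) hold unchanged for such stacks.
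\end{remark}

\begin{example}
Let $M$ be a moduli scheme of stable sheaves on a projective Calabi--Yau fourfold. Near a sheaf $E$, it has a Darboux chart with $\dim U=\dim\Ext^1(E,E)$ and $r=\dim\Ext^2(E,E)$; see \cite{BJ,OT}. Hence
\[
\dim Y+\jdim_YM\ge2-\chi(E,E),\qquad\sdim_EM\ge1-\half\chi(E,E)
\]
for every component $Y$ through $E$. Both lower bounds depend only on the Chern character of $E$, unlike the classical bound $\dim\Ext^1(E,E)-\dim\Ext^2(E,E)$.
\end{example}

\subsection{Lagrangians and cosections}

A $(-2)$-shifted symplectic derived scheme is the same thing as a Lagrangian in the point, regarded as $(-1)$-shifted symplectic. The first inequality extends to arbitrary targets.

\begin{corollary}
Let $L\to W$ be a Lagrangian morphism of derived schemes, with $W$ $(-1)$-shifted symplectic and $L$ of constant virtual dimension. Then every irreducible component $Y$ of $\pi^0L$ satisfies
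\[
\dim Y+\jdim_Y\pi^0L\ge\dim L.
\]
\end{corollary}
\begin{proof}
By \cite[Theorem 2.9]{PTVV}, the derived fibre product $X:=L\by_WL$ is $(-2)$-shifted symplectic. Since $\dim W=0$, we have $\dim X=2\dim L$. Take a general closed point $z\in Y$, and a component $Y'$ of $\pi^0X$ through $(z,z)$. As $\pi^0X$ is a locally closed subscheme of $\pi^0L\by\pi^0L$, we have $\dim Y'\le2\dim Y$. Enlarging an ideal cannot decrease its log canonical threshold, so (M4) also gives
\[
\jdim_{Y'}\pi^0X\le\jdim_{(z,z)}(\pi^0L\by\pi^0L)=2\jdim_Y\pi^0L.
\]
Now apply Theorem \ref{globalthm} to $Y'$.
\end{proof}

By \cite{KL}, a cosection localises a virtual class to its zero locus. The next result says that this locus is never too small, in the sense of jets, to support the class.

\begin{corollary}
Let $f$ be a section of a vector bundle $\sF$ on a smooth variety $U$, and let $\sigma\co\sF\to\sO_U$ satisfy $\sigma(f)=0$. Then at each of its points, the common zero scheme of $f$ and $\sigma$ has jet dimension and Skoda dimension at least $\dim U-\operatorname{rk}\sF$.
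\end{corollary}
\begin{proof}
Apply Theorem \ref{skodathm} to the isotropic section $(f,\sigma)$ of $\sF\oplus\sF^*$.
\end{proof}

\subsection{Persistence in families}

One of the main uses of Krull's theorem in deformation theory is to show that a moduli space of the expected dimension survives in every family. We now give the corresponding statement in our setting. The hypothesis is the local model for locally exact families of $(-2)$-shifted symplectic structures; see \cite{Par}, or \cite{Kar} for the analytic version.

\begin{proposition}\label{persistprop}
Let $U\to B$ be a smooth morphism from a variety to a smooth curve, and take an isotropic section of rank $r$ on $U$, with zero scheme $Z$. Take a closed point $z\in Z$ over $b\in B$, and write $d:=2\dim U_b-r$ for the virtual dimension of the fibre. Suppose that
\[
\jdim_zZ_b<\half d+1\qquad\text{or}\qquad\dim_zZ_b+\jdim_zZ_b<d+1.
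\]
Then every irreducible component of $Z$ through $z$ dominates $B$.
\end{proposition}
\begin{proof}
If $r\le1$ then $\phi=0$, so assume that $r\ge2$. Write $N:=\dim U_b$ and $\ell:=\lct_z(I\sO_{U_b})=N-\jdim_zZ_b$, and let $t$ be a local parameter at $b$. Suppose that some component $Y$ through $z$ is contained in $U_b$.

The first hypothesis says that $\ell>\frac r2-1$, so we may choose $c$ with $\frac r2-1<c<\ell$. At the generic point $\eta$ of $Y$, the function $t$ is nilpotent on $Z$. Take $m\ge0$ with $t^m\notin I_\eta$ and $t^{m+1}\in I_\eta$. For any divisorial valuation $v$ whose centre contains $\eta$, and hence $z$, (M5) gives
\[
A(v)+v(t^m)\ge v(t^{m+1})+c\,v(I)\ge(c+1)\,v(I).
\]
Since $c+1>\frac r2$ and $A(v)>0$, it follows that $t^m\in\cJ(I^{r/2})_\eta$. This contradicts Theorem \ref{skodathm}.

For the second hypothesis, note that $\codim_UY\ge N+1-\dim_zZ_b$, while $\lct_Y(I)\ge\lct_z(I)\ge\ell$ by (M5). Theorem \ref{krullthm} then gives
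\[
r\ge2N+1-\dim_zZ_b-\jdim_zZ_b,
\]
which is again a contradiction.
\end{proof}

The hypotheses involve only the germ of the central fibre. In particular, the second applies to all the derived schemes $T^*[-2]\bA^a\by C^b$ of Example \ref{conicex}. For $b>0$ their virtual classes vanish for dimension reasons, so deformation invariance of the class cannot show that they persist.

\end{document}
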